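# Divisibility of multiplicities and closed Reeb orbits on spheres and spherical space forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove multiplicity results for closed Reeb orbits with no convexity or index hypothesis. Every nondegenerate star-shaped hypersurface in $\mathbb R^{2n}$ has at least $\min(n,4)$ closed characteristics. This settles the nondegenerate multiplicity conjecture on $S^5$ and $S^7$. We also prove that conjecture on the lens spaces $L_m(1,\dots,1)$, $m\ge4$, in every dimension. Finally, every Reeb flow on a standard contact spherical space form with non-cyclic fundamental group has infinitely many closed orbits.

## 1. Introduction

Let $\Sigma\subset\mathbb C^n$, $n\ge2$, be a smooth compact hypersurface, strictly star-shaped about the origin. A *closed characteristic* is the image of a closed Reeb orbit. We call $\Sigma$ *nondegenerate* if no closed orbit, prime or iterated, has $1$ as an eigenvalue of its Poincaré map. The *multiplicity conjecture* asserts that $\Sigma$ has at least $n$ closed characteristics. Its version for prequantization bundles [Li, Conjecture 1.1] predicts $n$ prime orbits on $L_m(1,\dots,1)=S^{2n-1}/\mathbb Z_m$.

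**Previous results.** The case $n=2$ is understood [CHHL]. For $n\ge 3$ the following is known.

- The conjecture holds for dynamically convex $\Sigma$, by Çineli, Ginzburg and Gürel [CGG1].
- For nondegenerate forms it holds under hypotheses that exclude orbits of small index or mean index [GGM, DLLW, AM, Li]. On the sphere it suffices that all mean indices satisfy $|\Delta|\ge1$ [X1].
- For nondegenerate $\Sigma$ with no index hypothesis, the best bound is two [HL, AGKM]. The existence of a third orbit is recorded as open in [CGG3].

**Theorem A.** *Let $\Sigma$ be nondegenerate, with $r<\infty$ closed characteristics.*

1. *Every closed orbit has positive mean index.*
2. *If $r<n$, then at least two prime orbits have even Conley–Zehnder index and at least two have odd index.*

*In particular, every nondegenerate $\Sigma$ has at least $\min(n,4)$ closed characteristics.*

Negative mean index was excluded in [CGG2]. The absence of zero mean index is a conjecture that was known for nondegenerate hypersurfaces in $\mathbb R^6$; see the account in [X2]. Part 1 proves its nondegenerate case in all dimensions.

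**Theorem B.** *Let $\Gamma\subset U(n)$ be a finite non-cyclic group acting freely on $S^{2n-1}$. Every contact form defining the standard contact structure on $S^{2n-1}/\Gamma$ has infinitely many prime closed Reeb orbits.*

Theorem B has no nondegeneracy assumption. It is sharp, since a cyclic $\Gamma$ preserves an irrational ellipsoid. For $n=2$ it follows from [CHHL].

**Theorem C.** *Let $\Sigma$ be nondegenerate, with finitely many closed characteristics.*

1. *If $\Sigma$ is invariant under $z\mapsto e^{2\pi i/m}z$ with $m\ge4$, then at least $n$ closed characteristics are invariant under this map.*
2. *If $\Sigma=-\Sigma$, then at most $n$ closed characteristics are invariant under $-1$.*

*In particular, for $m\ge4$ every nondegenerate contact form on the standard $L_m(1,\dots,1)$ has at least $n$ prime closed orbits.*

Part 2 is a statement of Hofer–Zehnder type. Under dynamical convexity it follows from [CGG1].

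We do not settle the conjecture on the sphere for $n\ge5$ or for degenerate forms. The cases $m=2,3$ of Theorem C(1) also remain open.

**Method and credit.** The starting point is Rademacher's argument for a second short closed geodesic [Ra]. Passing to the quotient by the circle multiplies the local class of a $j$-fold iterate by $j$. He chooses a prime $p$ that divides none of the relevant multiplicities and contradicts the global behaviour of the quotient map at $p$.

We use this idea in the following form: a $j$-fold orbit with $p\nmid j$ contributes only torsion to $\mathbb Z_p$-equivariant cohomology. We find long action windows in which no multiplicity is divisible by $p$, while the cohomology at each level is torsion-free. This forces the indices to tile the integers (Proposition 7). In the symmetric case the same comparison shows that the non-contractible orbits cannot cancel one another (Proposition 9).

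Playing the Smith inequality against an a priori bound is due to Shelukhin [Sh]; see [Al] for generating functions. Maximizing a dimension to obtain long windows comes from [CGG1]. A related doubling comparison for Riemannian geodesics appears in [CDZ], where it is credited to a manuscript of OpenAI. Lemma 2 and Corollary 3 are versions, in our model, of results in [GS] and [CGG2]. The bounded-codimension device in Lemma 8 comes from the theory of the nonlinear Maslov index [Gi, GKPS].

**From now on $\Sigma$ has finitely many closed characteristics**, with prime periods $T_1,\dots,T_r$. Cohomology has field coefficients, and $\dim$ means total dimension.

## 2. A finite-dimensional model

Write $\Sigma=\{H=1\}$ with $H$ positively homogeneous of degree two. The flow $\varphi^\tau$ of $\dot z=i\nabla H(z)$ restricts to the Reeb flow on $\Sigma$. Let $\Gamma\subset U(n)$ be a finite group, possibly trivial, that preserves $H$ and acts freely off $0$. Up to sign, every contact form on the standard $S^{2n-1}/\Gamma$ arises from such an $H$.

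For $g\in\Gamma$, a *$g$-orbit of period $\tau>0$* is a trajectory on $\Sigma$ with $y(s+\tau)=gy(s)$, taken up to time shift. It runs along a $g$-invariant closed characteristic. The set
$$\mathcal S_g=\{\tau\in\mathbb R:\varphi^\tau z=gz\text{ for some }z\neq0\}$$
is discrete, and it contains $0$ only when $g=1$.

### The functional

We use the Clarke dual functional after convexification, as in [Vi]. Fix $\kappa$ with $\kappa/\pi$ irrational, so large that the Hessian of $\theta H+\kappa|z|^2/2$ lies between $\kappa/2$ and $2\kappa$ for $|\theta|\le2$. Let $F_\theta$ be the Legendre transform of this function.

Let $\mathcal E^g_k$ be the space of $H^1_{\rm loc}$ maps $w:\mathbb R\to\mathbb C^n$ with $w(s+k)=gw(s)$. Put $D=-i\partial_s+\kappa$. We allow any $k>0$ for which $D$ is invertible, which includes all positive integers. For a step function $\theta:[0,k]\to[-2,2]$ set
$$\Psi_\theta(w)=\int_0^k\Big(F_{\theta(s)}(Dw)-\tfrac12\langle w,Dw\rangle\Big)\,ds .$$
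This functional is $2$-homogeneous in $w$ and decreasing in $\theta$. Its critical points are the solutions of $\dot w=\theta(s)\,i\nabla H(w)$.

Let $E=E^g_k$ be the finite-dimensional sum of the eigenspaces of $D$ with eigenvalues in $(0,4\kappa)$. We have $F_\theta''\ge1/(2\kappa)$, and $D^{-1}\le1/(4\kappa)$ on $E^\perp$. So $\Psi_\theta$ is strongly convex along $E^\perp$. Define
$$f_\theta(v)=\min_{\eta\in E^\perp}\Psi_\theta(v+\eta),\qquad Y_\theta=\{v\in S(E):f_\theta(v)<0\},$$
where $S(E)$ is the unit sphere. The function $f_\theta$ is $C^1$, and its critical points correspond to those of $\Psi_\theta$. Projection and normalization give equivariant homotopy equivalences $\{\Psi_\theta<0\}\to Y_\theta$, compatible with inclusions. For constant $\theta=t$ we write $Y^g_{k,t}$, or just $Y_t$. In this case time shifts preserve $f_t$.

We record four standard properties.

**(F1) Invariance.** Call $\theta$ *regular* if $\int_0^k\theta\notin\mathcal S_g$. Then $f_\theta$ has no nonzero critical point. By Euler's identity, $0$ is a regular value of $f_\theta|_{S(E)}$. Hence, for regular $\theta\le\theta'$, the homotopy type of the inclusion $Y_\theta\subset Y_{\theta'}$ is unchanged by linear deformations that preserve the inequality and both integrals. This holds equivariantly for the centralizer of $g$.

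**(F2) Fixed spaces.** We have $E^g_k\subset E^{g^j}_{jk}$. On this subspace, the function $f_t$ for period $jk$ is $j$ times the one for period $k$. This follows from uniqueness of the minimizer $\eta$.

**(F3) Morse theory.** Since $\partial_tf_t<0$ on $S(E)$, the sets $Y_t$ are the strict sublevel sets of the function $\rho$ defined by $f_{\rho(v)}(v)=0$. At a level $t>0$, the critical set of $\rho$ consists of one circle for each $g$-orbit of period $kt$.

Near these circles $\rho$ is smooth. Indeed, $Dw$ is continuous and nowhere zero there, so the implicit function theorem applies to $D\eta$ in $C^0$. The linearized operator is Fredholm of index zero, and it is injective by strong convexity.

The group $H^*(Y_{t+\epsilon},Y_{t-\epsilon})$ is the sum of the local cohomologies of the circles. The same holds after dividing by a subgroup $G\subset\Gamma$ that centralizes $g$. A neighbourhood of a critical circle is the mapping torus of a transverse slice. By the Wang sequence, the local cohomology has *even* dimension, at most twice that of the critical groups on the slice.

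**(F4) Indices.** Suppose that $\Sigma$ is nondegenerate and that $g=e^{2\pi i\alpha}$ is scalar. For a $g$-orbit $y$ of period $\tau$ put
$$\mu(y)=\mu_-\big(e^{-2\pi i\alpha s/\tau}d\varphi^s_{y(0)},\ 0\le s\le\tau\big)+2n\alpha+1,$$
where $\mu_-$ is the lower semicontinuous Conley–Zehnder index. This does not depend on the choice of $\alpha$. For $g=1$ it is the usual index of a Reeb orbit. Write $B(\alpha)=1-2\{\alpha\}$, where $\{\alpha\}$ is the fractional part.

There is a constant $\iota=\iota(g,k)$ with the following properties.

- The circle of $y$ is Morse–Bott of index $\iota+\mu(y)-1$.
- For $g\ne1$, $f_0$ is a nondegenerate quadratic form of index $\iota-nB(\alpha)$.

To see this, write the Hessian in the variable $u=Dw$ as $\int\langle(A+\kappa)^{-1}u,u\rangle-\langle D^{-1}u,u\rangle$, where $A(s)$ is the Hessian of $tH$ along the orbit. Along strictly increasing families of $A$, both its Morse index and $\mu_-$ jump by the dimension of the kernel. So they differ by a constant.

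Let $x$ be a $\gamma$-orbit with $\gamma$ scalar. The iteration formula [Lo] reads
$$\mu(x^j)=j\Delta+\sum_{l=1}^{e}B(j\lambda_l),\qquad e\le n-1,\quad\lambda_l\notin\mathbb Q .\tag{1}$$
Here $\Delta$ is the mean index of $x$. The *slope* of $x$ is $\Delta$ divided by the period of $x$.

Let $G\subset\Gamma$ be a group of scalars, possibly trivial, and suppose that $x$ projects to a prime orbit of $\Sigma/G$. Call $x$ *alternating* if its Poincaré map has an odd number of eigenvalues in $(-1,0)$. The iterate $x^j$ is *bad* if $x$ is alternating and $j$ is even, and *good* otherwise.

The negative bundle over the circle of $x^j$ in $S(E)/G$ is orientable exactly when $x^j$ is good. Indeed, its monodromy has order dividing $j$. For even $j$, the $(-1)$-eigenspace has dimension equal to the difference of the Morse indices of $x^2$ and $x$. This is odd exactly when $x$ is alternating.

### Smith theory

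We use the following facts [Br, Chapters III and VII]. For a finite-dimensional $\mathbb Z_p$-pair $X$ with finite-dimensional cohomology,
$$\dim H^*(X^{\mathbb Z_p};\mathbb F_p)\le\dim H^*(X;\mathbb F_p).$$
If equality holds, then $H^*_{\mathbb Z_p}(X)\cong H^*(B\mathbb Z_p)\otimes H^*(X)$ as graded $H^*(B\mathbb Z_p)$-modules.

## 3. A uniform bound

In this section $\Sigma$ may be degenerate.

**Lemma 1.** *There is a compact interval $I_0\subset(0,1)$ of positive length on which, for $g=1$, the local cohomologies of the critical circles have bounded dimension. The bound is uniform in $k\in\mathbb N$, in the level $t\in I_0$, and in the field.*

*Proof.* We follow Gromoll and Meyer [GM]. Let the circle correspond to $x^j$, where $x$ is prime of period $T$ and $kt=jT$. Let $N$ be a common multiple of the orders of the roots of unity among the Floquet multipliers of $x$. Put $d=\gcd(j,N)$ and $k'=dT/t$.

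The kernel of the Hessian lies in $E^1_{k'}$, which is the fixed space of the shift by $k'$. The gradient is tangent to this fixed space. By the shifting theorem and (F2), the critical groups on a slice agree, up to a degree shift, with those of $x^d$ in the model of period $k'$.

There are finitely many pairs $(x,d)$. Choose $I_0$ so that $\kappa+2\pi lt/(dT)\notin\{0,4\kappa\}$ for all these pairs, all $l\in\mathbb Z$ and all $t\in I_0$. Then the spaces $E^1_{k'}$ consist of the same Fourier modes for all $t\in I_0$. The germs on the slices form a $C^1$-continuous family. Their critical points are uniformly isolated, because there are only finitely many closed characteristics. Hence their critical groups do not depend on $t$. Now apply (F3). ∎

**Lemma 2.** *There is $\ell>0$ with the following property. If $k\ge2\ell$, and $t,t'\in[0,1]$ are regular with $k(t'-t)\ge\ell$, then the restriction $H^*(E,Y^g_{k,t'})\to H^*(E,Y^g_{k,t})$ is zero.*

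*Proof.* Choose $c_0>0$ with $H\ge c_0|z|^2/2$, and put $\kappa'=\kappa+c_0$. Choose $\ell$ with $c_0\ell\ge6\pi$ and $\kappa\ell,\kappa'\ell\notin2\pi\mathbb Z$. By (F1) we may replace $t,t'$ by step functions $\theta_0\le\theta_1$ with $\theta_0=0$ and $\theta_1=1$ on $[0,\ell]$.

On $H^1([0,\ell],\mathbb C^n)$ consider
$$Q_b(w)=\int_0^\ell\Big(\frac{|Dw|^2}{2b}-\frac12\langle w,Dw\rangle\Big)=\frac1{2b}\int_0^\ell\Big(|(D-\tfrac b2)w|^2-\tfrac{b^2}4|w|^2\Big).$$
The interval $[0,\ell]$ contributes $Q_\kappa$ to $\Psi_{\theta_0}$, and at most $Q_{\kappa'}\le Q_\kappa$ to $\Psi_{\theta_1}$. Multiplication by a phase conjugates $D-b/2$ to $-i\partial_s$. Hence, for $b=\kappa,\kappa'$, the form $Q_b$ is nondegenerate on $H^1_0$, of index $2n\lfloor b\ell/2\pi\rfloor$.

Split $H^1=N_+\oplus N_-\oplus V$ orthogonally for $Q_\kappa$. Here $N_\pm$ are the positive and negative parts of $H_0^1$, and $\dim_{\mathbb R}V=4n$. The index of $Q_{\kappa'}$ on $H^1_0$ is at least $\dim N_-+6n$. So there is $w_0\in H_0^1$ that satisfies $Q_{\kappa'}(w_0)<0$ and is $Q_{\kappa'}$-orthogonal to $N_-\oplus V$. Extend elements of $H^1_0$ by zero to $[0,k]$.

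Shrinking the $N_+$-component deforms $\{\Psi_{\theta_0}<0\}$, within itself, into the set where $w|_{[0,\ell]}\in N_-\oplus V$. For such $w$ and $0\le s\le1$,
$$\Psi_{\theta_1}\big((1-s)w+sw_0\big)\le(1-s)^2\Psi_{\theta_0}(w)+s^2Q_{\kappa'}(w_0)<0 .$$
So the inclusion of negative sets is homotopic to the constant map with value $w_0$. ∎

By the exact sequence of the triple, $H^*(E,Y_t)$ injects into $H^*(Y_{t'},Y_t)$. We may choose $k(t'-t)\le\ell+1$. Then only boundedly many orbits have period in $[kt,kt']$. Lemma 1 and (1) now give the following.

**Corollary 3.** *There are an open interval $I\subset(0,1)$ and constants $k_*,b_*,C$ such that*
$$\dim H^*(E,Y^1_{k,t})\le b_*$$
*for every field, every integer $k\ge k_*$ and every regular $t\in I$. If $\Sigma$ is nondegenerate, each degree occurring in this cohomology is within $C$ of $\iota+c\,kt$, where $c$ is the slope of some prime orbit.*

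## 4. Three lemmas on iterated indices

All orbits in this section satisfy (1) and have positive mean index.

**Lemma 4 (recurrence).** *Fix orbits $x_1,\dots,x_s$, positive integers $N,L$, and $\epsilon>0$. There is a set of positive integers $d$, with bounded gaps, for which there are $K_i\in N\mathbb N$ satisfying*
$$|K_i\Delta_i-d|<\epsilon,\qquad\mu(x_i^{K_i+j})=d+\mu(x_i^j)\quad(1\le j\le L).$$

*Proof.* We may assume that $|\Gamma|$ divides $N$. Take $d$ such that all the numbers $d/(N\Delta_i)$ and $d\lambda_{il}/\Delta_i$ are very close to integers. These $d$ are return times of a translation of a torus, so they have bounded gaps. Let $K_i$ be the multiple of $N$ nearest to $d/\Delta_i$. By (1), the integer $\mu(x_i^{K_i+j})-\mu(x_i^j)$ is close to $d$, hence equal to $d$. ∎

**Lemma 5.** *For integers $0<j_0\le q$, as $\epsilon\downarrow0$,*
$$\sum_{j>0,\ j\equiv j_0\ (q)}e^{-\epsilon\mu(x^j)}=\frac1{\epsilon q\Delta}+\frac12-\frac{j_0}q+o(1).$$

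*Proof.* If $\mu(x^j)$ is replaced by $j\Delta$, this is the expansion of a geometric series. The error is
$$-\epsilon\sum_j e^{-\epsilon j\Delta}\big(\mu(x^j)-j\Delta\big)+O(\epsilon).$$
It tends to zero, because each $B(j\lambda_l)$ has mean zero along the progression by equidistribution. ∎

For a prime closed orbit $x$, put $\beta(x)=1/\Delta$ if $x$ is alternating and $\beta(x)=2/\Delta$ otherwise. All good iterates of $x$ have index of the same parity as $\mu(x)$.

**Lemma 6.** *Suppose that all large integers of that parity are attained by the same number of good iterates of $x$. Then $\beta(x)=1$.*

*Proof.* By counting, the common number is $\beta=\beta(x)$. So $\beta$ is a positive integer and $\Delta$ is rational. Choose an even $N$ with $N\Delta\in2\mathbb Z$. Choose a $\mathbb Q$-linear map $\psi:\mathbb R\to\mathbb Q$ such that $\psi(1)=0$ and each $v_l=\psi(\lambda_l)$ is a nonzero integer.

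Let $\mathcal J$ be the set of odd integers if $x$ is alternating, and $\mathbb Z$ otherwise. For $s\in\mathbb R$ and $j\in\mathcal J$ put
$$\mu_s(j)=j\Delta+\sum_lB(j\lambda_l+sv_l).$$
Call $s$ *singular for $j$* if some $j\lambda_l+sv_l$ is an integer. For each $j$ such $s$ form a discrete set. Applying $\psi$ gives $j=-\psi(s)$, so each $s$ is singular for at most one $j$.

Suppose that $s$ is singular for no $j$. Every rational relation among the $\lambda_l$ modulo $\mathbb Q$ is satisfied by the $v_l$. Kronecker's theorem therefore gives multiples $K\to\infty$ of $N$ with $K\lambda_l\to sv_l$ modulo $1$. Then $\mu(x^{K+j})-K\Delta\to\mu_s(j)$ for each $j$. It follows that $\mu_s$ takes values in $\mu(x)+2\mathbb Z$ and takes each of these values exactly $\beta$ times.

Thus $s\mapsto\mu_s(j)$ is a step function. Suppose it jumps at $s_0$ away from a value $\nu$. Only finitely many other $j'$ can ever take the value $\nu$, and $s_0$ is singular for none of them. So the multiplicity of $\nu$ would change at $s_0$, which is impossible.

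Hence $\mu_s(j)$ is constant off its singular set. Integration over $s\in[0,1]$ shows that the constant is $j\Delta$. Taking $s=0$ gives $\mu(x^j)=j\Delta$ for every good iterate. So $\Delta$ is an integer, and it is even if $x$ is not alternating. In both cases $\beta\le1$. ∎

## 5. Proof of Theorem A

Let $\Sigma$ be nondegenerate and take $\Gamma$ trivial. Let $m_\mu$ be the number of good closed orbits of index $\mu$.

**Proposition 7.** *All slopes are positive, and $m_{\mu+2}=m_\mu$ for all $\mu\ge n$.*

*Proof.* **Step 1: choice of a window.** Fix a large $L$, and then an odd prime $p$ with $p\min T_i>(r+2)(L+2)$. Work over $\mathbb F_p$.

By Corollary 3, the function $\dim H^*(E,Y^1_{k,t})$ attains its maximum, over $k\ge k_*$ and regular $t\in I$, at some $(k_0,t_0)$. For $k=k_0$ it is constant on an interval $J\subset I$ around $t_0$.

Let $k=p^\nu k_0$ with $\nu\ge1$, and let $\mathbb Z_p$ act by the time shift $k/p$. By (F2), the fixed pair is the model of period $k/p$. By maximality, the Smith inequality is an equality for every regular $t\in J$. So $H^*_{\mathbb Z_p}(E,Y^1_{k,t})$ is free over $H^*(B\mathbb Z_p)$.

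Lower all degrees by $\iota$, and let $P_{kt}(z)$ be the Poincaré polynomial of $H^*(E,Y^1_{k,t})$. The equivariant Poincaré series is then $P_{kt}(z)/(1-z)$.

For large $\nu$, the interval $kJ$ contains an interval $W=[\tau,\tau']$ such that:

- its length is between $L$ and $L+1$;
- its endpoints are not in $\mathcal S_1$;
- it contains no multiple of any $pT_i$.

Thus *no orbit with period in $W$ has multiplicity divisible by $p$*.

**Step 2: the identity in the window.** The group $\mathbb Z_p$ acts freely on the corresponding critical circles. By (F4), a good orbit $y$ contributes $z^{\mu(y)-1}(1+z)$ to equivariant cohomology. A bad orbit contributes nothing, since $p$ is odd.

Let $Y_\pm$ be the sublevel sets just above and below one of these levels. The module $H^*_{\mathbb Z_p}(Y_+,Y_-)$ is finite-dimensional, so every homomorphism from it to a free module is zero. Hence
$$0\to H^*_{\mathbb Z_p}(E,Y_+)\to H^*_{\mathbb Z_p}(E,Y_-)\to H^*_{\mathbb Z_p}(Y_+,Y_-)\to0$$
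is exact. Summing over the levels gives
$$(1-z^2)\sum_y z^{\mu(y)-1}=P_\tau-P_{\tau'},$$
where $y$ runs over the good orbits with period in $W$.

Take $\nu$ so large that $\tau\gg L$. Terms belonging to different slopes then lie in disjoint ranges of degrees. So for each slope $c$,
$$(1-z^2)\sum_{y\text{ of slope }c}z^{\mu(y)-1}=P^c_\tau-P^c_{\tau'}.\tag{2}$$
Here $P^c_\tau$ has nonnegative coefficients with sum at most $b_*$, and its exponents are within $C$ of $c\tau$. The same holds with $\tau'$ in place of $\tau$. The constants $b_*$ and $C$ do not depend on $p$ or $L$.

**Step 3: positivity.** Setting $z=1$ in (2) gives $P^c_\tau(1)=P^c_{\tau'}(1)=:b$. Differentiating at $z=1$ gives
$$2\,\#\{y\text{ of slope }c\}\le b\,c\,(\tau'-\tau)+2b_*C .$$
The left side tends to infinity with $L$. Hence $c>0$.

**Step 4: periodicity.** Let $m^c_\mu$ count the good orbits of slope $c$ and index $\mu$. By (1) and (2), $m^c_{\mu+2}=m^c_\mu$ for $c\tau+C'\le\mu\le c\tau'-C'$, where $C'$ is independent of $L$. So this equality holds on arbitrarily long intervals.

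Apply Lemma 4 to the prime orbits of slope $c$. Iterates $x_i^{K_i+j}$ with $j\le0$ have index less than $d+n$. Therefore every finite block of the sequence $(m^c_\mu)_{\mu\ge n}$ recurs with bounded gaps. It then recurs inside one of the long intervals, and so it is $2$-periodic. Now sum over $c$. ∎

This proves Theorem A(1). For part 2 we use the following known result on positive equivariant symplectic homology [GG, Proposition 3.3; GGM, Proposition 3.1]:

> For nondegenerate $\Sigma$ there is a chain complex over $\mathbb Q$, generated by the good closed orbits and graded by $\mu$, whose homology is $\mathbb Q$ in degrees $n+1,n+3,\dots$ and zero otherwise.

Give a prime orbit the sign $+$ if $\mu(x)\equiv n+1\pmod 2$, and the sign $-$ otherwise. For each sign define:

- $r_\pm$, the number of prime orbits of that sign;
- $s_\pm$, the number of non-alternating ones among them;
- $\beta_\pm$, the sum of their numbers $\beta(x)$;
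- $S_\pm=\sum z^{\mu(y)}$, summed over their good iterates, with $z=e^{-\epsilon}$.

Put $R=z^{n+1}/(1-z^2)$. By Lemma 5,
$$S_\pm=\frac{\beta_\pm}{2\epsilon}-\frac{s_\pm}2+o(1),\qquad R=\frac1{2\epsilon}-\frac n2+o(1).$$

Let $U_\pm\ge0$ be the Poincaré series of the boundaries in the two parities. Then $S_+=R+U_++zU_-$ and $S_-=U_-+zU_+$. Hence
$$S_+-z^{-1}S_-\le R\le S_+-zS_- .$$
Comparing first the poles and then the constant terms gives
$$\beta_+-\beta_-=1,\qquad n\le s_+-s_-+\beta_- .\tag{3}$$

By Proposition 7 and Lemma 6, $r_\pm=1$ implies $\beta_\pm=1$.

If $r_-\le1$, then $\beta_-=r_-$, and (3) gives $n\le r_++r_-=r$.

If $r_+\le1$, then (3) forces $\beta_+=1$ and $\beta_-=0$. So $r_-=0$, and again $n\le r$.

Thus $r<n$ implies $r_+\ge2$ and $r_-\ge2$. ∎

## 6. Symmetric hypersurfaces

In this section $\Sigma$ may be degenerate. Let $G\subset\Gamma$ be a nontrivial cyclic $p$-group, and work over $\mathbb F_p$. Let $a\in H^2(BG)$ be the Chern class of a faithful character $\chi$. Then $H^*(BG)$ is a free $\mathbb F_p[a]$-module with generators in degrees $0$ and $1$.

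Call $t$ *generic* if it is not a rational multiple of any $T_i$. A generic $t$ is regular for all $g$ and all integers $k$. For $g\in G$ and regular $t$, consider the map
$$H^*(BG)\to H^*(Y^g_{k,t}/G).$$
Let $h^g_{k,t}$ be its rank and $\delta^g_{k,t}$ the dimension of its cokernel. By the exact sequence of the pair, $\delta^g_{k,t}$ is the dimension of the $a$-torsion submodule of $H^*_G(E,Y^g_{k,t})$.

**Lemma 8.** *For integers $k\ge k_*$ and regular $t\in I$, we have $\delta^1_{k,t}\le16nb_*$.*

*Proof.* For a $G$-invariant functional $\Psi$ on a space $\mathcal E$, write $M(\Psi)=H^*_G(\mathcal E,\{\Psi<0\})$. We first show that $a^{8n}$ kills the torsion of $M(\Psi_t)$.

*Restriction.* Let $Z$ be the kernel of a continuous equivariant linear surjection $\mathcal E\to\mathbb C^n\oplus\mathbb C^n$, and put $U=\{\Psi<0\}$. The Euler class of the target is a unit times $a^{2n}$, and it vanishes on $U\setminus Z$. The set $U$ is covered by $U\setminus Z$ and a tubular neighbourhood of $U\cap Z$. So $a^{2n}$ kills $H^*_G(U,U\cap Z)$. It therefore kills the kernel and the cokernel of $M(\Psi)\to M(\Psi|_Z)$.

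*Gluing.* Let $\Psi_1=\Psi_t$ and $\Psi_2=\Psi_{-t}$ on $\mathcal E^1_k$. Fix $g\in G\setminus\{1\}$. Let $\Psi_3$ be the functional on $\mathcal E^g_{2k}$ with $\theta=t$ on $[0,k]$ and $\theta=-t$ on $[k,2k]$. Since $\int\theta=0\notin\mathcal S_g$, property (F1) deforms $\Psi_3$ to a nondegenerate Hermitian form. So $M(\Psi_3)$ is torsion-free.

The restriction of $\Psi_3$ to $\{w(0)=w(k)=0\}$ coincides with the restriction of $\Psi_1\oplus\Psi_2$ to $\{w_1(0)=w_2(0)=0\}$. Apply the restriction step to both. It follows that $a^{4n}$ kills the torsion of $M'=M(\Psi_1\oplus\Psi_2)$.

*Separating the factors.* Put $X_i=(\mathcal E^1_k,\{\Psi_i<0\})$ and $M_i=M(\Psi_i)$. The inclusion
$$\{\Psi_1+\Psi_2<0\}\subset\{\Psi_1<0\}\cup\{\Psi_2<0\}$$
is an equivariant equivalence over each set $\{\Psi_i<0\}$, by shrinking the other variable. Over their intersection it is an equality. So $M'=H^*_G(X_1\times X_2)$ by Mayer–Vietoris.

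Let $G\times G$ act on $S^1$ by $\chi(g_1g_2^{-1})$. The Künneth formula and the Gysin sequence give an injection
$$M_1\otimes_{\mathbb F_p[a]}M_2\hookrightarrow M'':=H^*_{G\times G}(X_1\times X_2\times S^1).$$
The Wang sequence over the circle $S^1/(G\times G)$ exhibits $M''$ as an extension of $\ker(1-\sigma)$ by $\operatorname{coker}(1-\sigma)$. Here $\sigma$ acts on $M'$ through a generator of $G$ on one factor.

The image of $1-\sigma$ lies in the kernel of $M'\to H^*(BG)$, which is torsion. So $a^{4n}$ kills the torsion of both $\ker(1-\sigma)$ and $\operatorname{coker}(1-\sigma)$. Hence $a^{8n}$ kills the torsion of $M''$. The module $M_2$ is finitely generated of positive rank, so it has a free summand. Thus $M_1$ embeds in $M''$, and $a^{8n}$ kills its torsion.

*Counting.* We get $\delta^1_{k,t}\le8n\dim(M_1/aM_1)$. The Gysin and Wang sequences give
$$\dim(M_1/aM_1)\le\dim H^*_G(X_1\times S^1)\le2\dim H^*(X_1)\le2b_*.\qquad∎$$

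Suppose $g$ generates $G$. Call a $g$-orbit *visible* if its circle in $S(E^g_k)/G$ has nonzero local cohomology.

**Proposition 9.** *There are an integer $k_0$ and an open interval $J\subset I$, with $k_0J\cap\mathcal S_1=\emptyset$, such that the following hold for all $k=p^\nu k_0$.*

1. *For generic $t\in J$, we have $\delta^g_{k,t}=0$ for all $g\in G\setminus\{1\}$, and $h^1_{pk,t}=\sum_{g^p=1}h^g_{k,t}$.*
2. *Let $g$ generate $G$. Each number in $kJ$ is the period of at most one visible $g$-orbit. For large $\nu$, some visible $g$-orbit has period in $kJ$.*
3. *If $G$ is central in $\Gamma$, every such visible orbit runs along a $\Gamma$-invariant closed characteristic.*

*Proof.* (1) Let $g_0\in G$ and $\gamma=g_0^p$. On $E^\gamma_{pk}$, let $\sigma$ be $g_0^{-1}$ times the shift by $k$, so that $\sigma^p=1$. On each joint eigenspace of $\sigma$ and $G$, the group $G$ acts by a faithful character. So $\sigma$ agrees there with exactly one element of $G$ of order dividing $p$. Hence
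$$E^\gamma_{pk}=\bigoplus_{g^p=\gamma}E^g_k .$$
The fixed set of $\sigma$ on $S(E^\gamma_{pk})/G$ is the disjoint union of the spaces $S(E^g_k)/G$.

The cohomology of a lens space $S(E)/G$ is a quotient of $H^*(BG)$ of dimension $\dim_{\mathbb R}E$. Therefore
$$\dim H^*(Y/G)=h+\delta,\qquad\dim H^*(S(E)/G,Y/G)=\dim_{\mathbb R}E-h+\delta .$$
Apply the Smith inequality to both groups, using (F2). The terms $\dim_{\mathbb R}E$ cancel, and we obtain
$$\delta^\gamma_{pk,t}-\sum_{g^p=\gamma}\delta^g_{k,t}\ \ge\ \Big|h^\gamma_{pk,t}-\sum_{g^p=\gamma}h^g_{k,t}\Big| .\tag{4}$$

By Lemma 8, $\delta^1_{k,t}$ attains a maximum at some $(k_0,t_0)$. Take a small interval $J\subset I$ around $t_0$ with $k_0J\cap\mathcal S_1=\emptyset$. By (4) with $\gamma=1$, the number $\delta^1_{k,t}$ is maximal for all $k=p^\nu k_0$ and all generic $t\in J$. The same inequality then gives the formula for $h^1$, and it gives $\delta^g_{k,t}=0$ for $g$ of order $p$. For larger orders, use $\delta^g_{k,t}\le\delta^{g^p}_{pk,t}$ and induction.

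(2) By (1), the cohomologies of $Y_{t\pm\epsilon}/G$ are both quotients of $H^*(BG)$. So their relative cohomology is a subquotient of that $\mathbb F_p[a]$-module. The class $a$ acts on it by zero, because $a$ vanishes on a neighbourhood of a circle. Hence it has dimension at most one in each parity. By (F3), each visible orbit contributes dimension at least two. This proves uniqueness.

Suppose that no visible orbit has period in $kJ$. Then $Y_t/G\to Y_{t'}/G$ is a cohomology isomorphism for all generic $t<t'$ in $J$. So is $Y_t\to Y_{t'}$, since $\mathbb F_p[G]$ is an iterated extension of trivial modules. For large $k$, Lemma 2 then gives $H^*(E,Y_t)=0$. Thus $Y_t$ has Euler characteristic $1$, which contradicts the freeness of the $G$-action.

(3) The group $\Gamma$ permutes the $g$-orbits and preserves period and visibility. Apply (2). ∎

## 7. Proofs of Theorems B and C

### Theorem B

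Suppose there are only finitely many prime orbits, and that $\Gamma$ is nontrivial. A group with a fixed-point-free representation is a Frobenius complement, so $\Gamma$ has nontrivial centre [Hu, V.8.18]. (If $|\Gamma|$ is even, it simply contains $-1$.) Take $G$ central of prime order.

Proposition 9 gives a $\Gamma$-invariant closed characteristic. The group $\Gamma$ acts freely on this circle and commutes with the flow, so it acts by time shifts. Hence $\Gamma$ is cyclic. ∎

### Theorem C(1)

Let $\Gamma$ be the group of $m$-th roots of unity. If $m=6$, put $q=3$. Otherwise $m$ has a divisor $q$ equal to $4$, to $9$, or to a prime at least $5$. Let $\zeta=e^{2\pi i/q}$ and $G=\langle\zeta\rangle$.

Suppose there are $s$ closed characteristics invariant under $G$. Following the $i$-th one for $1/q$ of its period gives a $\gamma_i$-orbit $x_i$, where $\gamma_i$ generates $G$. Define $w_i\in(\mathbb Z/q)^\times$ by $\gamma_i^{w_i}=\zeta$.

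Fix $l\in(\mathbb Z/q)^\times$ and put $g=\zeta^l$. The $g$-orbits are the iterates $x_i^j$ with $j\equiv lw_i\pmod q$. By (F4), they are visible exactly when they are good. For $q=4$ all these $j$ are odd, so all these orbits are good.

For large $k=p^\nu k_0$, each $x_i$ has a good iterate of this form with period in $kJ$. By Proposition 9(3), all $s$ characteristics are $\Gamma$-invariant. If $m=6$, the Poincaré map of $x_i$ is therefore a square, so $x_i$ is not alternating. It remains to prove that $s\ge n$.

**Step 1: the indices form one progression.** For generic $t\in J$, the module $H^*(Y^g_{k,t}/G)$ is a quotient of $H^*(BG)$. So its degrees of each parity form an initial segment. Each good orbit adds two consecutive degrees. Hence the good $g$-orbits with period in $kJ$, ordered by period, have indices that increase in steps of $2$. Letting $k\to\infty$ shows that all $x_i$ have the same slope $c$, and that $c>0$.

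Fix $\tau>0$ outside $\mathcal S_g$. Apply Lemma 4 with $N=2q$, with $L$ large and $\epsilon$ small, and choose $d$ with $[d/c,d/c+\tau]\subset kJ$. Since $0,\tau\notin\mathcal S_g$, the map $x_i^j\mapsto x_i^{K_i+j}$ is a bijection from the good $g$-orbits of period less than $\tau$ onto those with period in this interval. It adds $d$ to every index.

As $\tau$ is arbitrary, the indices of all good $g$-orbits are $\mu_1,\mu_1+2,\mu_1+4,\dots$ for some $\mu_1$, each occurring once.

**Step 2: the first term.** The space $Y^g_{k,0}/G$ has the homotopy type of a lens space, with cohomology in the degrees below $h_0=\iota-nB(l/q)$. For large $k$ and generic $t\in J$, consider
$$A^*=H^*(Y^g_{k,t}/G,\;Y^g_{k,0}/G).$$

By Step 1, the local cohomologies supply at most one generator in each degree, starting in degree $\iota+\mu_1-1$. The two lowest generators belong to the same circle, so the lowest one cannot cancel. Thus the lowest degree of $A^*$ is $\iota+\mu_1-1$.

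On the other hand, $A^*$ is the part in degrees $\ge h_0$ of a quotient module of $H^*(BG)$. Its Euler characteristic is zero, so both parities occur. Hence its lowest degree is $h_0$. We conclude that
$$\mu_1=1-nB(l/q).$$

**Step 3: counting.** Summing $e^{-\epsilon\mu}$ over the good $g$-orbits gives
$$\frac{e^{-\epsilon\mu_1}}{1-e^{-2\epsilon}}=\frac1{2\epsilon}+\frac n2B(l/q)+o(1).$$
Compute the same sum by Lemma 5, subtracting the bad iterates. The constant terms give
$$nB(l/q)=\sum_{i=1}^sB(lw_i/q)-\sum_{x_i\text{ alternating}}B(lw_i'/q),\qquad 2w_i'\equiv w_i\pmod q .\tag{5}$$
The last sum is absent when $q=3$ or $q=4$. This identity holds for every unit $l$.

For a prime power $q$, consider the odd functions $l\mapsto B(lw/q)$ on $(\mathbb Z/q)^\times$, with one $w$ from each pair $\pm w$. They are linearly independent. This is equivalent to the classical nonvanishing of the generalized Bernoulli numbers $B_{1,\chi}$ for odd Dirichlet characters $\chi$ [Wa, Chapter 4].

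Compare the coefficients of $B(l/q)$ in (5). Each $i$ contributes at most $1$, unless $x_i$ occurs in the last sum with $w_i\equiv1$ and $w_i'\equiv-1$. That would force $q=3$, in which case the last sum is absent. Hence $s\ge n$.

The $s$ invariant characteristics project to distinct prime orbits on the lens space. ∎

### Theorem C(2)

Take $G=\Gamma=\{\pm1\}$. Let $T_1,\dots,T_s$ be the periods of the symmetric closed characteristics. By Proposition 9(1), for $k=2^\nu k_0$ and generic $t\in J$,
$$h^1_{k,t}=h^1_{k_0,t}+\sum_{0\le\nu'<\nu}h^{-1}_{2^{\nu'}k_0,\,t}.\tag{6}$$
Over $\mathbb F_2$ every $(-1)$-orbit is visible. Since $\delta^{-1}=0$, each such orbit raises the corresponding term $h^{-1}$ by $2$.

Fix a small $\epsilon>0$. By recurrence of a linear flow on a torus, for large $\nu$ there are generic $t<t'$ in $J$ with $k(t'-t)<\epsilon$, and points $t_i\in(t,t')$ with $kt_i\in T_i\mathbb Z$ for all $i\le s$.

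Since $k_0t_i\notin T_i\mathbb Z$, some $2^{\nu'}k_0t_i$ with $0\le\nu'<\nu$ is an odd multiple of $T_i/2$. This number is the period of a $(-1)$-orbit on the $i$-th characteristic. So (6) gives
$$h^1_{k,t'}-h^1_{k,t}\ge2s .$$
The image of $H^*(BG)$ in each $H^*(Y/G)$ is a truncated polynomial ring on a class of degree one. Hence $H^*(Y^1_{k,t'}/G,\,Y^1_{k,t}/G)$ is nonzero in $2s$ consecutive degrees.

By (F4) and (1), its degrees lie within $O(\epsilon)$ of the intervals $\iota+c\,kt+[-n,n-1]$, where $c$ runs over the finitely many slopes. For large $k$ these intervals are far apart. Therefore $2s-1\le2n-1+O(\epsilon)$, and so $s\le n$. ∎
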